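\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Cor}{Corollary}
\newtheorem{proposition}{Proposition}

\def\re{\mathbb R}
\def\N{\mathscr N}
\def\M{\mathscr M}
\def\GL{{\rm GL}}
\def\tr{{\rm tr}}
\def\conv{{\rm conv}}

\begin{document}
\title{Distance preserving operators on the Banach--Mazur compactum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A theorem of Artstein-Avidan and Milman, extended to Banach spaces by Iusem, Reem and Svaiter, identifies the Fenchel conjugation as essentially the only order reversing isomorphism on convex functions. When normed spaces are considered up to isometry the order disappears, and the structure which remains is the Banach--Mazur distance. We prove that this distance alone characterizes duality: for every $n\ge 2$, the only isometries of the Banach--Mazur compactum of $n$-dimensional real normed spaces are the identity and the map $X\mapsto X^*$. The result also holds for isometries between connected open subsets. Hence every finite dimensional normed space is determined, up to duality, by the metric geometry of an arbitrarily small ball around it.
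\end{abstract}

\section{Introduction}\label{s1}

Artstein-Avidan and Milman showed in \cite{AM} that the Fenchel conjugation can be recognized from a single elementary property. Call a bijection $T$ between two classes of functions {\it fully order preserving} if $f\le g$ is equivalent to $T(f)\le T(g)$, and {\it fully order reversing} if $f\le g$ is equivalent to $T(f)\ge T(g)$. On the lower semicontinuous proper convex functions on $\re^n$, a bijection of the first kind differs from the identity, and one of the second kind differs from the conjugation, only by an affine change of variables, a positive factor and an affine summand. Iusem, Reem and Svaiter \cite{IRS} carried both statements over to Banach spaces. The questions on order reversing operators which they left open were answered by Cheng and Luo \cite{ChL}.

Order isomorphisms and dualities have been described in many other settings, among them:
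\begin{itemize}
\item[i)] norms on $\re^n$ (see \cite{Gru}, which predates \cite{AM}) and convex bodies containing the origin in their interior (see \cite{BoS}),
\item[ii)] seminorms and sublinear functions on Banach spaces (see \cite{ChL}),
\item[iii)] Lipschitz functions, and convex functions on locally convex spaces (see \cite{AuG}),
\item[iv)] interiors of cones, in finite and in infinite dimension (see \cite{Wal}, \cite{RoT}).
\end{itemize}

In each of these results the objects live on a fixed underlying space, and duality is determined only up to a change of variables. In the geometry of normed spaces, however, duality is an operation $X\mapsto X^*$ on {\it isometry classes}. Changes of variables have been factored out there, and the order has been lost with them. What survives is the Banach--Mazur distance
$$
d_{BM}(X,Y)=\min\{\|T\|\,\|T^{-1}\|: T:X\to Y \hbox{ is a linear isomorphism}\}.
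$$
Its logarithm turns the set $\M_n$ of isometry classes of $n$-dimensional real normed spaces into a compact metric space, the {\it Banach--Mazur compactum} (see \cite{Tom}). Duality preserves this distance. The counterpart of the problem studied in \cite{AM} and \cite{IRS} is to decide whether any other nontrivial operator does.

We prove that none does. If $n\ge2$ and $\Phi:\M_n\to\M_n$ preserves the Banach--Mazur distance, then
$$
\Phi(X)=X\ \hbox{ for all } X,\qquad\hbox{or}\qquad \Phi(X)=X^*\ \hbox{ for all } X
$$
(see Corollary \ref{c3}). More generally, the same alternative holds for every isometry from a nonempty connected open subset of $\M_n$ onto an open subset of $\M_m$, and such an isometry exists only if $m=n$ (see Theorem \ref{t1}).

As far as we know, the isometries of $\M_n$ had not been determined for any $n\ge2$. The closest results in spirit are Royden's theorem on Teichm\"uller space \cite{Roy} and its analogues for Outer space \cite{FrM} and for the Gromov--Hausdorff space \cite{IvT}. In convexity, isometries have been classified for the Hausdorff metric on convex bodies \cite{GrL}, and for Thompson's metric on finite dimensional cones, where order reversing maps also appear \cite{Wal}.

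Our argument differs from those of \cite{AM} and \cite{IRS} because the order has to be reconstructed before it can be used. The compactum is the quotient of the space $\N_n$ of norms on $\re^n$ by the group $\GL(n)$, and the main task is to lift an isometry of $\M_n$ to $\N_n$. Covering space theory does not apply, since the group is not discrete. We replace it by three observations. First, for a dense set of pairs of spaces, the operator which attains $d_{BM}$ is unique up to a scalar (Proposition \ref{p4}). Second, the metric of $\M_n$ detects whether three spaces can be placed so that every two of them are in optimal position (Proposition \ref{p6}). Third, every finite set of norms can be approximated inside a simply connected network of such triangles, with almost no loss of length (Proposition \ref{p7}). The resulting lifting turns out to be fully order preserving or fully order reversing, and these two cases lead to the identity and to duality.

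The density statement in Proposition \ref{p4} does not involve isometries, and may be useful in other questions on Banach--Mazur positions.

\section{The optimal positions}\label{s2}

We fix $n\ge2$ and identify $\re^n$ with its dual through the scalar product $\langle\cdot,\cdot\rangle$. The Euclidean norm and its unit sphere are denoted by $|\cdot|$ and $\mathbb S$. Let $\N_n$ be the set of norms on $\re^n$, with the pointwise order. Statements on differentiability or analyticity of a norm always refer to $\re^n\setminus\{0\}$, and a norm is called strictly convex if its unit ball is. The dual norm of $p$ is $p^*(u)=\max\{\langle u,x\rangle:p(x)\le1\}$, so that $(p^*)^2/2$ is the Fenchel conjugate of $p^2/2$. For $p,q\in\N_n$ put
$$
d_+(p,q)=\max_{x\ne0}\log\frac{p(x)}{q(x)},\qquad d(p,q)=\max\{d_+(p,q),d_+(q,p)\}.
$$
Thus $d(p,q)\le r$ means that $e^{-r}p\le q\le e^rp$. The open ball $B(p,r)$ of the metric $d$ is a convex set of functions. The maps $p\mapsto p^*$ and $p\mapsto p\circ g$, with $g\in\GL(n)$, preserve $d$.

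Two compactness facts will be used without further mention. Closed balls of $\N_n$ are compact, by the Arzel\`a--Ascoli theorem. If the sequences $(p_j)$ and $(p_j\circ g_j)$ are bounded in $\N_n$, then $(g_j)$ has a subsequence converging in $\GL(n)$.

Write $[p]=\{p\circ g:g\in\GL(n)\}$. Then $\M_n$ is the set of these classes, and we give it the metric
\begin{equation}\label{e1}
\rho([p],[q])=\min_{g\in\GL(n)}d(p,q\circ g)=\tfrac12\log d_{BM}\big((\re^n,p),(\re^n,q)\big).
\end{equation}
The set $[B(p,r)]$ is the open ball of radius $r$ around $[p]$. Duality is the isometry $a\mapsto a^*$ of $\M_n$ given by $[p]^*=[p^*]$.

\begin{Def}\label{d1}
\begin{itemize}
\item[i)] A norm $p$, or its class, is {\rm rigid} if $p\circ g=p$ holds only for $g=\pm I$.
\item[ii)] A pair of norms $(p,q)$ is {\rm optimal} if $d(p,q)=\rho([p],[q])$.
\item[iii)] A pair of classes $([p],[q])$ is {\rm locked} if the minimum in \eqref{e1} is attained at only one $g$, up to sign.
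\end{itemize}
\end{Def}

Item (iii) is symmetric and does not depend on the representatives. If $(a,b)$ is locked, then for each $p\in a$ there is exactly one $q\in b$ such that $(p,q)$ is optimal.

Our first statement is known. It expresses the hyperconvexity of $\N_n$ (see \cite{Hae}), and the formula in item (ii) is that of McShane. A map is called nonexpansive if it does not increase distances.

\begin{proposition}\label{p1}
\begin{itemize}
\item[i)] If $p_1,\dots,p_k\in\N_n$ and $r_1,\dots,r_k\ge0$ satisfy $d(p_i,p_j)\le r_i+r_j$ for all $i,j$, then some $p\in\N_n$ satisfies $d(p,p_i)\le r_i$ for all $i$.
\item[ii)] A nonexpansive map $\phi$ from a nonempty subset $Z_0$ of a finite metric space $(Z,\delta)$ into $\N_n$ has a nonexpansive extension to $Z$.
\end{itemize}
\end{proposition}

\begin{proof}
In (i) take $p=\max_ie^{-r_i}p_i$. In (ii) send $z$ to $\max_{y\in Z_0}e^{-\delta(z,y)}\phi(y)$.
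\end{proof}

We will need a supply of rigid norms. Let $\xi_0(x)=x_1+\dots+x_n$ and $\xi_j(x)=x_j$ for $1\le j\le n$, and consider the norm
$$
\omega(x)=|x|+\sum_{j=0}^n\left(|x|^{2j+3}+|\xi_j(x)|^{2j+3}\right)^{1/(2j+3)},
$$
which is of class $C^2$. Let us call {\it polynomial} a norm of the form $\big(\sum_i\langle u_i,\cdot\rangle^{2k}\big)^{1/(2k)}$, where finitely many vectors $u_i$ span $\re^n$. Polynomial norms are analytic and strictly convex. They tend to $\max_i|\langle u_i,\cdot\rangle|$ as $k\to\infty$, so any two norms can be approximated by polynomial norms with a common $k$.

\begin{proposition}\label{p2}
\begin{itemize}
\item[i)] If $p$ is a norm of class $C^\infty$ and $\lambda>0$, then $p+\lambda\omega$ is rigid.
\item[ii)] The rigid norms form a dense open subset of $\N_n$.
\end{itemize}
\end{proposition}

\begin{proof}
i) For $0\le j\le n$, the nonzero points near which $p+\lambda\omega$ is not of class $C^{2j+3}$ are exactly those of $\bigcup_{i\le j}\ker\xi_i$. A linear isometry of $p+\lambda\omega$ preserves each of these unions, and hence each hyperplane $\ker\xi_j$. It is therefore a scalar, which must be $\pm1$.

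ii) Density follows from (i). Let $p_j\to p$ with $p$ rigid. If $g_j$ is a linear isometry of $p_j$, all cluster points of $(g_j)$ equal $\pm I$. Thus the isometry group of $p_j$, taken modulo $\pm I$, eventually lies in any given neighborhood of the identity in $\GL(n)/\{\pm I\}$. A Lie group has no small subgroups, so $p_j$ is eventually rigid.
\end{proof}

Being locked passes from a pair to the pairs which lie between its members.

\begin{proposition}\label{p3}
If $(a,b)$ is locked and $\rho(a,b)=\rho(a,c)+\rho(c,c')+\rho(c',b)$, then $(c,c')$ is locked.
\end{proposition}

\begin{proof}
Choose $p\in a$, $z\in c$, $z'\in c'$, $q\in b$ such that $(p,z)$, $(z,z')$ and $(z',q)$ are optimal. If $d(z,z'\circ g)=\rho(c,c')$, then
$$
d(p,q\circ g)\le d(p,z)+d(z,z'\circ g)+d(z'\circ g,q\circ g)=\rho(a,b).
$$
This applies in particular to $g=I$. Since $(a,b)$ is locked, every such $g$ equals $\pm I$.
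\end{proof}

Our next goal is the density of locked pairs. It rests on a volume comparison.

\begin{Lem}\label{l1}
Let $p$ be a differentiable and strictly convex norm, $P\ne\{0\}$ a nonempty closed cone, not necessarily convex, and $g\in\GL(n)$ with $gP\subset P$. Assume that $p\circ g\le p$ on a neighborhood of $P\setminus\{0\}$, with equality on $P$. Then $|\det g|\le1$. If $|\det g|=1$, then $p\circ g=p$ on a nonempty open set.
\end{Lem}

\begin{proof}
Let $P_1=\{x\in P:p(x)=1\}$. For $0<\delta<1$ consider the open sets
$$
V=\{y:\langle\nabla p(x),y\rangle>1-\delta\hbox{ for some }x\in P_1\},\qquad \Omega=V\cap\{p<1\}.
$$
By strict convexity and compactness, $\Omega$ lies in any given neighborhood of $P_1$ when $\delta$ is small. Fix $\delta$ so that $p\circ g\le p$ on $\Omega$. If $x\in P_1$, then $gx\in P_1$ and $p-p\circ g$ has a local minimum at $x$, so that $g^T\nabla p(gx)=\nabla p(x)$. Hence $gV\subset V$, and
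$$
\Omega\subset V\cap\{p\circ g<1\}\subset g^{-1}\Omega .
$$
Since $\Omega$ has finite positive volume, $|\det g|\le1$.

If $|\det g|=1$, the three sets have the same volume, so the open set $V\cap\{p\circ g<1<p\}$ is empty. Take $y\in V$ with $p(y)=1$. It lies in the closure of $\Omega$, so $p(gy)\le1$. If the inequality were strict, $(1+\varepsilon)y$ would belong to that empty set for small $\varepsilon>0$. Thus $p\circ g=p$ on the open cone generated by $V\cap\{p=1\}$.
\end{proof}

\begin{proposition}\label{p4}
The locked pairs are dense in $\M_n\times\M_n$.
\end{proposition}

\begin{proof}
By Proposition \ref{p2}(ii), it suffices to approximate $([p],[q])$ when $p,q$ are polynomial norms with a common exponent and $p$ is rigid. Let $r=\rho([p],[q])$. If $r=0$ the pair is already locked, so assume that $r>0$.

Let $O=\{g\in\GL(n):d(p\circ g,q)=r\}$. For $g\in O$ consider the contact sets
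$$
P^\pm(g)=\{x:q(x)=e^{\pm r}p(gx)\}.
$$
They are real algebraic cones which meet only at $0$. Both contain nonzero points, for otherwise a scalar multiple of $g$ would give a distance smaller than $r$. Real algebraic sets satisfy the descending chain condition, so we can choose $g\in O$ for which $P^+(g)\cup P^-(g)$ is minimal under inclusion. After replacing $p$ by $p\circ g$, we may assume that $g=I$. Write $P^\pm=P^\pm(I)$.

We now move both norms towards each other. For $0<t<r/2$ put $s=r-2t$ and
$$
p_t=\frac{\sinh(r-t)\,p+\sinh(t)\,q}{\sinh r}.
$$
This is a familiar geodesic of Thompson's metric (cf.\ \cite{Nus}). The norm $p_t$ is analytic and strictly convex. Both $p_t/p$ and $q/p_t$ are strictly increasing functions of $q/p\in[e^{-r},e^r]$. Evaluating them at the endpoints gives
\begin{equation}\label{e2}
e^{-t}p\le p_t\le e^tp,\qquad e^{-s-t}p_t\le q\le e^{s+t}p_t .
\end{equation}
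In each chain, the right inequality is an equality exactly on $P^+$, and the left one exactly on $P^-$. Define the norms
$$
w(x)=\min_{y+z=x}\{q(y)+e^sp_t(z)\},\qquad q_t=\max\{w,e^{-s}p_t\}.
$$
We claim that
\begin{itemize}
\item[a)] $e^{-s}p_t\le q_t\le e^sp_t$,
\item[b)] $e^{-t}q_t\le q\le e^tq_t$, with equality on the right only on $P^+$ and on the left only on $P^-$,
\item[c)] $q_t=e^{\pm s}p_t$ on a neighborhood of $P^\pm\setminus\{0\}$.
\end{itemize}
Item (a) is clear. The left part of (b) follows from $w\le q$ and \eqref{e2}. For the right part, if $x=y+z$ then
$$
q(y)+e^sp_t(z)\ge q(y)+e^{-t}q(z)\ge e^{-t}q(x),
$$
and equality throughout forces $y=0$ and $x\in P^+$. As for (c), near a nonzero point of $P^-$ we have $w\le q<e^{-s}p_t$, and so $q_t=e^{-s}p_t$. At a nonzero $x\in P^+$ the norms $q$ and $e^{s+t}p_t$ touch, so their gradients agree and $q^*(e^s\nabla p_t(x))=e^{-t}<1$. For $y$ near $x$, the functional $\langle e^s\nabla p_t(y),\cdot\rangle$ is therefore dominated by $q$ as well as by $e^sp_t$, and hence by $w$. This gives $w(y)\ge e^sp_t(y)$, and (c) follows.

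By \eqref{e2}, (a), (b) and the triangle inequality, $\rho([p_t],[q_t])=s$. Also $(p_t,q_t)\to(p,q)$ as $t\to0$, and $p_t$ is rigid for small $t$. Fix such a $t$, and let $g$ satisfy $d(p_t\circ g,q_t)=s$. It remains to prove that $g=\pm I$. We have
$$
q\le e^tq_t\le e^{t+s}p_t\circ g\le e^rp\circ g,\qquad q\ge e^{-t}q_t\ge e^{-t-s}p_t\circ g\ge e^{-r}p\circ g,
$$
so $g\in O$. At a point $x\in P^\pm(g)$ the corresponding chain consists of equalities, which means that
$$
x\in P^\pm,\qquad q_t(x)=e^{\pm s}p_t(gx),\qquad gx\in P^\pm .
$$
Minimality gives $P^\pm(g)=P^\pm$, and then $gP^\pm\subset P^\pm$. The descending sequence of algebraic sets $g^jP^\pm$ stabilizes, so $gP^\pm=P^\pm$.

Now (c) shows that $p_t\circ g\le p_t$ near $P^-\setminus\{0\}$, with equality on $P^-$. It also shows that $p_t\le p_t\circ g$ near $P^+\setminus\{0\}$, that is, $p_t\circ g^{-1}\le p_t$ near $P^+\setminus\{0\}$, with equality on $P^+$. Lemma \ref{l1}, applied to $(g,P^-)$ and to $(g^{-1},P^+)$, yields $|\det g|=1$, and then $p_t\circ g=p_t$ on an open set. By analyticity this identity holds on the connected set $\re^n\setminus\{0\}$. Since $p_t$ is rigid, $g=\pm I$.
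\end{proof}

We close this section with a way to produce explicit locked pairs: it suffices that the ratio of two nearby norms oscillates between its extreme values. An $\eta$-net is a subset of $\mathbb S$ within distance $\eta$ of every point of $\mathbb S$.

\begin{proposition}\label{p5}
Let $Q\subset\N_n$ be a compact set of rigid differentiable norms. There exists $\eta>0$ with the following property. Suppose that $z,z'\in\N_n$ are within distance $\eta$ of some $p\in Q$, let $r=d(z,z')$, and suppose that each of the sets $\{z=e^rz'\}$ and $\{z=e^{-r}z'\}$ contains an $\eta$-net. Then $(z,z')$ is optimal and $([z],[z'])$ is locked.
\end{proposition}

\begin{proof}
Otherwise there are $\eta_j\to0$, norms $z_j,z_j'$ satisfying the hypotheses with $\eta_j$ and $r_j$, and $g_j\ne\pm I$ with $d(z_j,z_j'\circ g_j)\le r_j$. Along a subsequence, $z_j$, $z_j'$ and $z_j'\circ g_j$ converge to the same $p\in Q$. As $p$ is rigid, after changing signs and passing to a further subsequence we have $g_j=I+t_jA_j$, with $t_j>0$, $t_j\to0$ and $A_j\to A\ne0$.

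Fix $x\in\mathbb S$. There are $x_j\to x$ with $z_j(x_j)=e^{r_j}z_j'(x_j)$, and hence with $z_j'(g_jx_j)\ge z_j'(x_j)$. If $u_j$ is a subgradient of $z_j'$ at $g_jx_j$, then
$$
t_j\langle u_j,A_jx_j\rangle\ge z_j'(g_jx_j)-z_j'(x_j)\ge0 .
$$
Since $u_j\to\nabla p(x)$ (see \cite[Theorem 24.5]{Roc}), we get $\langle\nabla p(x),Ax\rangle\ge0$. Similarly, there are $y_j\to x$ with $z_j'(g_jy_j)\le z_j'(y_j)$, and subgradients at $y_j$ give $\langle\nabla p(x),Ax\rangle\le0$. Thus $\langle\nabla p(x),Ax\rangle=0$ for all $x\ne0$. Consequently $p\circ e^{tA}=p$ for all $t$, which contradicts the rigidity of $p$.
\end{proof}

\section{The lifting of an isometry}\label{s3}

From now on $n,m\ge2$, the sets $U\subset\M_n$ and $U'\subset\M_m$ are nonempty and open, and $\Phi:U\to U'$ is a bijection which preserves $\rho$. In this section $B=B(p_0,R)$ is a ball of $\N_n$ with $[B]\subset U$.

\begin{Def}\label{d2}
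A {\rm lifting} of $\Phi$ on $B$ is a nonexpansive map $F:B\to\N_m$ such that $[F(p)]=\Phi[p]$ for all $p\in B$.
\end{Def}

We will prove that liftings exist and are essentially unique. The first step shows that $\Phi$ respects triangles with optimal sides.

\begin{proposition}\label{p6}
Let $p_1,p_2,p_3\in B$ be pairwise optimal, and assume that $(\Phi[p_i],\Phi[p_j])$ is locked for $i\ne j$. If $q_i\in\Phi[p_i]$ are such that $(q_1,q_2)$ and $(q_1,q_3)$ are optimal, then $(q_2,q_3)$ is optimal.
\end{proposition}

\begin{proof}
By the triangle inequality there are $r_1,r_2,r_3\ge0$ with $r_i+r_j=d(p_i,p_j)$ for $i\ne j$. Apply Proposition \ref{p1}(i), including also $p_0$ with the radius $\max_id(p_0,p_i)$. We obtain $p\in B$ with $d(p,p_i)\le r_i$ for $i=1,2,3$. Take $q\in\Phi[p]$. Since $\rho(\Phi[p],\Phi[p_i])\le r_i$, there are $q_i'\in\Phi[p_i]$ with $d(q,q_i')\le r_i$. For $i\ne j$,
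$$
d(q_i',q_j')\le r_i+r_j=\rho([p_i],[p_j])=\rho(\Phi[p_i],\Phi[p_j]),
$$
so the $q_i'$ are pairwise optimal. After composing them with a common linear map, we may assume that $q_1'=q_1$. The pairs being locked, $q_2'=q_2$ and $q_3'=q_3$.
\end{proof}

A {\it grid} is a set $\Gamma=\{0,1,\dots,M\}^k$, in which $u$ and $v$ are declared adjacent if $\|u-v\|_\infty=1$. The graph distance in $\Gamma$ is $\|u-v\|_\infty$. The following proposition is the core of the construction.

\begin{proposition}\label{p7}
Given $p_1,\dots,p_k\in B$ and $\varepsilon>0$, there exist a grid $\Gamma$, a map $h:\Gamma\to B$ and points $w_1,\dots,w_k\in\Gamma$ such that
\begin{itemize}
\item[i)] if $u,v$ are adjacent, then $(h(u),h(v))$ is optimal and $(\Phi[h(u)],\Phi[h(v)])$ is locked,
\item[ii)] $d(h(w_i),p_i)\le\varepsilon$ for all $i$,
\item[iii)] for all $i,j$, some path in $\Gamma$ joins $w_i$ to $w_j$ and has the sum of $d(h(u),h(v))$ over its edges at most $d(p_i,p_j)+\varepsilon$.
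\end{itemize}
\end{proposition}

\begin{proof}
Choose $0<R'<R$ with $d(p_0,p_i)\le R'$ for all $i$, and $\beta\in(0,1)$ with $3\beta<R-R'$. At the end $\beta$ will be taken small in terms of $\varepsilon$ and $R'$.

\smallskip
\noindent{\it Step 1: a regular family of norms.} Give the cube $K=[0,2R']^k$ the maximum metric. The points $y^i=(d(p_i,p_j))_{j=1}^k$ of $K$ satisfy $\|y^i-y^j\|_\infty=d(p_i,p_j)$. The map
$$
f_0(y)=\max\{e^{-R'}p_0,e^{-y_1}p_1,\dots,e^{-y_k}p_k\}
$$
is nonexpansive on $K$, and it satisfies $f_0(y^i)=p_i$ and $d(f_0(y),p_0)\le R'$. Put
$$
f(y)=\lambda\omega+\Big(e^{-NR'}\tilde p_0^{\,N}+\sum_{j=1}^ke^{-Ny_j}\tilde p_j^{\,N}\Big)^{1/N}.
$$
Here the $\tilde p_j$ are $C^\infty$ norms close to the $p_j$, $N$ is large and $\lambda>0$ is small, so that $d(f(y),f_0(y))\le\beta$ on $K$. The map $f$ is also nonexpansive, and its values are rigid by Proposition \ref{p2}(i). Let $\eta$ be given by Proposition \ref{p5} for $Q=f(K)$.

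The derivatives of the norms $f(y)$ up to order two are uniformly bounded on $\mathbb S$, and their Hessians dominate that of $\lambda|\cdot|$. Let $\psi$ be a smooth even function on $\mathbb S$, extended homogeneously of degree $0$. For all small $|t|$, uniformly in $y\in K$, the Hessian of $f(y)e^{t\psi}$ at each $x\in\mathbb S$ is positive definite on $x^\perp$. By homogeneity it has $x$ in its kernel. Therefore $f(y)e^{t\psi}$ is a norm.

\smallskip
\noindent{\it Step 2: a locked pair for each edge.} Let $\Gamma=\{0,\dots,M\}^k$, and put
$$
\tau=2R'/M,\qquad\ell=(1+\beta)\tau,\qquad f_u=f(\tau u)\quad(u\in\Gamma).
$$
Color the edges of $\Gamma$ so that two distinct edges get different colors whenever they have endpoints within graph distance $4/\beta$. All degrees are less than $3^k$, so a greedy coloring uses at most $\nu$ colors, where $\nu$ depends only on $k$ and $\beta$. Fix smooth even functions $\psi_1,\dots,\psi_\nu:\mathbb S\to[-1,1]$ with pairwise disjoint supports, each of which equals $1$ on an $\eta$-net and $-1$ on another one. They do not depend on $M$.

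For each edge $E=\{u,v\}$, of color $c$ and with its endpoints ordered arbitrarily, define
$$
z_{E,u}=f_u\,e^{7\ell\psi_c/2},\qquad z_{E,v}=f_u\,e^{-7\ell\psi_c/2}.
$$
Fix $M$ so large that all these functions are norms and $8\ell\le\min\{\beta,\eta\}$. Their classes then lie in $U$. We have $d(z_{E,u},z_{E,v})=7\ell$, and by Proposition \ref{p5} this pair is optimal and its pair of classes is locked.

Let $E\ne E'$ be edges, $w\in E$, $w'\in E'$ and $\kappa=\|w-w'\|_\infty$. We claim that
\begin{equation}\label{e3}
d(z_{E,w},z_{E',w'})<(\kappa+6)\ell .
\end{equation}
The norms of the form $f_u$ from which these two are built are at distance at most $(\kappa+2)\tau$. If the colors differ, the perturbations have disjoint supports, and the left side of \eqref{e3} is at most $(\kappa+2)\tau+7\ell/2<(\kappa+6)\ell$. If the colors agree, it is at most $(\kappa+2)\tau+7\ell$. In this case $\kappa>4/\beta$, so $(\kappa-1)\beta>3$ and $(\kappa+2)\tau<(\kappa-1)\ell$. The claim follows.

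\smallskip
\noindent{\it Step 3: locking the images.} Apply Proposition \ref{p4} in $\M_m$. Since $U'$ is open, the pairs $(a,b)$ for which $(\Phi a,\Phi b)$ is locked are dense in $U\times U$. For an edge $E=\{u,v\}$, let such pairs $(a,b)$ tend to $([z_{E,u}],[z_{E,v}])$. Choose $\hat z_{E,u}\in a$ tending to $z_{E,u}$, and $\hat z_{E,v}\in b$ optimal with $\hat z_{E,u}$. Every cluster point of the norms $\hat z_{E,v}$ belongs to $[z_{E,v}]$ and is optimal with $z_{E,u}$, so it equals $z_{E,v}$.

We can thus choose for each edge an optimal pair $(\hat z_{E,u},\hat z_{E,v})$, as close as we wish to $(z_{E,u},z_{E,v})$, such that $(\Phi[\hat z_{E,u}],\Phi[\hat z_{E,v}])$ is locked. The number $\ell_E=d(\hat z_{E,u},\hat z_{E,v})-6\ell$ is then as close as we wish to $\ell$.

Give each edge $E$ the length $\ell_E$. For each $w\in E$, attach to $w$ a new vertex $(E,w)$ by an edge of length $3\ell$. Let $\delta$ be the path metric of the enlarged graph. If the approximation is good enough, the map $(E,w)\mapsto\hat z_{E,w}$ is nonexpansive for $\delta$. Indeed, for the two new vertices of one edge both distances equal $6\ell+\ell_E$, and for all other pairs the finitely many strict inequalities \eqref{e3} persist. We also require that $\ell_E\le(1+2\beta)\tau$ and $d(\hat z_{E,w},z_{E,w})\le\ell/2$. Proposition \ref{p1}(ii) extends this map nonexpansively to the enlarged graph. Let $h$ be the restriction of the extension to $\Gamma$.

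\smallskip
\noindent{\it Step 4: verification.} If $w\in E$, then
$$
d(h(w),f_w)\le d(h(w),\hat z_{E,w})+d(\hat z_{E,w},f_w)\le3\ell+4\ell+\tau\le\beta .
$$
Hence $d(h(w),f_0(\tau w))\le2\beta$ and $h(w)\in B$. For $E=\{u,v\}$, the successive distances between the four norms
$$
\hat z_{E,u},\quad h(u),\quad h(v),\quad\hat z_{E,v}
$$
are at most $3\ell$, $\ell_E$ and $3\ell$. The sum of these three numbers is $\rho([\hat z_{E,u}],[\hat z_{E,v}])$, so they are exactly the successive distances between the four classes. In particular $(h(u),h(v))$ is optimal. The images of the four classes under $\Phi$ have the same mutual distances, and Proposition \ref{p3} shows that $(\Phi[h(u)],\Phi[h(v)])$ is locked. This proves (i).

Finally, choose $w_i\in\Gamma$ with $\|\tau w_i-y^i\|_\infty\le\tau$. Then $d(h(w_i),p_i)\le3\beta$. Along a path with $\|w_i-w_j\|_\infty$ edges, the sum in (iii) is at most $(1+2\beta)(d(p_i,p_j)+2\beta)$. Items (ii) and (iii) follow if $\beta$ is small enough.
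\end{proof}

\begin{proposition}\label{p8}
Let $q_0\in\Phi[p_0]$. There exists a lifting $F$ of $\Phi$ on $B$ with $F(p_0)=q_0$. If $q_0$ is rigid, this lifting is unique.
\end{proposition}

\begin{proof}
Take $p_1,\dots,p_k\in B$ with $p_1=p_0$, and $\varepsilon>0$. Let $\Gamma,h,w_i$ be as in Proposition \ref{p7}. We construct norms $H(u)\in\Phi[h(u)]$, for $u\in\Gamma$, such that $(H(u),H(v))$ is optimal for all adjacent $u,v$.

Choose $H(0)$ arbitrarily, and suppose that $H$ has been constructed on $\Gamma_{j-1}=\{0,\dots,j-1\}^k$. For $u\in\Gamma_j$, let $u'\in\Gamma_{j-1}$ have the coordinates $\min\{u_i,j-1\}$. If $u\ne u'$, define $H(u)$ as the element of $\Phi[h(u)]$ which is optimal with $H(u')$. If $u,v\in\Gamma_j$ are adjacent, any two of the points $u,v,u',v'$ are adjacent or equal. The pairs $(H(v'),H(u'))$ and $(H(v'),H(v))$ are optimal, so $(H(u'),H(v))$ is optimal by Proposition \ref{p6}. The same proposition, applied to $u',u,v$, shows that $(H(u),H(v))$ is optimal. When two of the three points coincide, these conclusions are trivial. This completes the induction.

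For adjacent $u,v$ we now have $d(H(u),H(v))=d(h(u),h(v))$. Therefore
$$
d(H(w_i),H(w_j))\le d(p_i,p_j)+\varepsilon,\qquad\rho([H(w_i)],\Phi[p_i])\le\varepsilon .
$$
After composing all $H(u)$ with a common linear map, we may also assume that $d(H(w_1),q_0)\le\varepsilon$. Letting $\varepsilon\to0$ along a subsequence, we find $q_i\in\Phi[p_i]$ with $q_1=q_0$ and $d(q_i,q_j)\le d(p_i,p_j)$. So the conditions required of $F$ can be met on every finite subset of $B$. They are closed conditions in the product over $p\in B$ of the compact sets $\{q\in\Phi[p]:d(q,q_0)\le R\}$, and Tychonoff's theorem provides $F$.

Now let $q_0$ be rigid, let $F_1,F_2$ be two such liftings, and let $p\in B$. Apply Proposition \ref{p7} to the two norms $p_0$ and $p$. A lifting maps optimal pairs to optimal pairs, because it does not increase $d$ and $\Phi$ preserves $\rho$. By Proposition \ref{p7}(i), if $F_2(h(u))=F_1(h(u))\circ g$ at one vertex $u$, then the same relation holds at the adjacent vertices, and hence on all of $\Gamma$. Letting $\varepsilon\to0$, we obtain $g\in\GL(m)$ with $F_2(p_0)=F_1(p_0)\circ g$ and $F_2(p)=F_1(p)\circ g$. The first equation gives $g=\pm I$, and so $F_2(p)=F_1(p)$.
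\end{proof}

\begin{Cor}\label{c1}
Assume that $p_0$ and $q_0\in\Phi[p_0]$ are rigid, $[B(p_0,R)]\subset U$ and $[B(q_0,R)]\subset U'$. Then the lifting $F$ with $F(p_0)=q_0$ is an isometry of $B(p_0,R)$ onto $B(q_0,R)$.
\end{Cor}

\begin{proof}
Let $F'$ be the lifting of $\Phi^{-1}$ on $B(q_0,R)$ with $F'(q_0)=p_0$. The maps $F'\circ F$ and $F\circ F'$ are liftings of the identity which fix $p_0$ and $q_0$ respectively. By uniqueness they are identity maps. So $F$ and its inverse are both nonexpansive.
\end{proof}

\section{The order preserving and the order reversing cases}\label{s4}

Until the proof of Theorem \ref{t1}, we keep $p_0,q_0,R$ and $F$ as in Corollary \ref{c1}. We show first that $F$ carries with it both the linear group and the order. As usual, $\mathfrak{gl}(n)$ denotes the Lie algebra of real $n\times n$ matrices.

\begin{proposition}\label{p9}
We have $m=n$. There is an automorphism $\Theta$ of $\mathfrak{gl}(n)$ such that
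\begin{equation}\label{e4}
F(p\circ e^A)=F(p)\circ e^{\Theta(A)}
\end{equation}
for all $p\in B(p_0,R/2)$ and all $A$ in a fixed neighborhood of $0$. Moreover, there is a ball $B'\subset B(p_0,R/2)$ centered at $p_0$ on which one of the following holds:
\begin{itemize}
\item[i)] $\Theta(I)=I$ and $d_+(F(p),F(p'))=d_+(p,p')$, so that $F$ is fully order preserving,
\item[ii)] $\Theta(I)=-I$ and $d_+(F(p'),F(p))=d_+(p,p')$, so that $F$ is fully order reversing.
\end{itemize}
\end{proposition}

\begin{proof}
Let $g\in\GL(n)$ satisfy $d(p_0\circ g,p_0)<R/2$. Since $F(p_0\circ g)\in[q_0]$ and $q_0$ is rigid, there is a unique $\theta(g)\in\GL(m)/\{\pm I\}$ with $F(p_0\circ g)=q_0\circ\theta(g)$. It depends continuously on $g$. The map $p\mapsto F(p\circ g)\circ\theta(g)^{-1}$ is a lifting of $\Phi$ on $B(p_0,R/2)$ which sends $p_0$ to $q_0$. By Proposition \ref{p8},
$$
F(p\circ g)=F(p)\circ\theta(g)\qquad\hbox{for all }p\in B(p_0,R/2).
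$$
It follows that $\theta(gg')=\theta(g)\theta(g')$ for $g,g'$ near $I$. A continuous local homomorphism of Lie groups is induced by a homomorphism of their Lie algebras, so we obtain $\Theta:\mathfrak{gl}(n)\to\mathfrak{gl}(m)$ satisfying \eqref{e4}. The same construction for $F^{-1}$ gives a homomorphism which is inverse to $\Theta$, because $p_0$ and $q_0$ are rigid. Hence $m=n$ and $\Theta$ is an automorphism.

It preserves the center, so $\Theta(I)=\sigma I$ for some $\sigma\in\re$. Fix a small $t\in(0,R/2)$. By \eqref{e4}, $F(e^tp)=e^{\sigma t}F(p)$ on $B(p_0,R/2)$, and $|\sigma|=1$ because $F$ is an isometry. Let $B'=B(p_0,t/2)$. Any two norms $p,p'$ at distance at most $t$ satisfy
$$
d_+(p,p')=d(e^tp,p')-t .
$$
Applying this identity to $p,p'\in B'$ and to their images gives (i) if $\sigma=1$ and (ii) if $\sigma=-1$. The statements on the order follow, since $p\le p'$ is equivalent to $d_+(p,p')\le0$.
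\end{proof}

We recall two classical facts. First, every automorphism of $\mathfrak{sl}(n,\re)$ has the form $A\mapsto TAT^{-1}$ or, when $n\ge3$, the form $A\mapsto-TA^TT^{-1}$, with $T\in\GL(n)$ (see \cite[Chapters IX and X]{Jac}). Second, for a norm $p$ consider the compact set
$$
\Lambda_p=\{xu^T:\ p(x)=p^*(u)=\langle u,x\rangle=1\},
$$
which consists of matrices of rank one and trace one. Since $d_+(p\circ g,p)$ is the logarithm of the operator norm of $g$ on $(\re^n,p)$, Lumer's formula for the numerical range (see \cite{BoD}) reads
\begin{equation}\label{e5}
\lim_{t\downarrow0}\frac{d_+(p\circ e^{tA},p)}t=\max_{Z\in\Lambda_p}\tr(AZ).
\end{equation}

\begin{proposition}\label{p10}
In case {\rm (i)} of Proposition \ref{p9}, $\Phi[p]=[p]$ for all $p\in B'$.
\end{proposition}

\begin{proof}
Replacing $q_0$ by $q_0\circ T$ replaces $F$ by $F(\cdot)\circ T$ and $\Theta$ by $T^{-1}\Theta(\cdot)T$. As $\Theta$ preserves $\mathfrak{sl}(n,\re)$ and fixes $I$, we may assume that either $\Theta(A)=A$, or $n\ge3$ and
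$$
\Theta(A)=\tfrac2n(\tr A)I-A^T .
$$
Both maps are self-adjoint for the bilinear form $\tr(AZ)$. Let $p\in B'$ be differentiable and strictly convex, and let $q=F(p)$. By \eqref{e4}, \eqref{e5} and Proposition \ref{p9}(i),
$$
\max_{Z\in\Lambda_p}\tr(AZ)=\max_{Z\in\Lambda_q}\tr(\Theta(A)Z)\qquad\hbox{for all }A.
$$
Hence $\conv\,\Lambda_p=\Theta(\conv\,\Lambda_q)$. The extreme points of the two convex hulls lie in $\Lambda_p$ and $\Lambda_q$, so $\Theta$ maps some $Z\in\Lambda_q$ to a matrix of rank one. But $\frac2nI-Z^T$ has rank at least $n-1$, which rules out the second form of $\Theta$. Thus $\conv\,\Lambda_p=\conv\,\Lambda_q$.

Take $x$ with $p(x)=1$, and let $u=\nabla p(x)$ and $Z=xu^T$. For $Z'=yv^T\in\Lambda_p$ we have $\tr(ZZ')=\langle u,y\rangle\langle v,x\rangle\le1$. Equality forces $y=\pm x$ by strict convexity, and then $Z'=Z$ by differentiability. So $Z$ is an extreme point of the common convex hull, and $Z\in\Lambda_q$. This means that $q(x)\nabla p(x)$ is a subgradient of $q$ at $x$. By homogeneity, the locally Lipschitz function $\log q-\log p$ has zero gradient wherever it is differentiable. It is therefore constant on $\re^n\setminus\{0\}$, and $\Phi[p]=[q]=[p]$. The norms $p$ considered here are dense in $B'$, and the result follows by continuity.
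\end{proof}

The order reversing case reduces to the one just treated.

\begin{Cor}\label{c2}
In case {\rm (ii)} of Proposition \ref{p9}, $\Phi[p]=[p]^*$ for all $p\in B'$.
\end{Cor}

\begin{proof}
The map $p\mapsto F(p)^*$ is the lifting of the isometry $a\mapsto(\Phi a)^*$ which sends $p_0$ to the rigid norm $q_0^*$. Since $(q\circ g)^*=q^*\circ(g^T)^{-1}$, its associated automorphism is $A\mapsto-\Theta(A)^T$, which fixes $I$. Since $d_+(q^*,\tilde q^*)=d_+(\tilde q,q)$, it satisfies (i) of Proposition \ref{p9} on $B'$. Now apply Proposition \ref{p10}.
\end{proof}

We are ready for the main result.

\begin{Thm}\label{t1}
Let $n,m\ge2$, let $U\subset\M_n$ be nonempty, open and connected, and let $U'\subset\M_m$ be open. If $\Phi:U\to U'$ is a bijection which preserves the Banach--Mazur distance, then $m=n$, and either $\Phi(a)=a$ for all $a\in U$, or $\Phi(a)=a^*$ for all $a\in U$.
\end{Thm}

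\begin{proof}
By Proposition \ref{p2}(ii), the classes $a\in U$ such that $a$ and $\Phi(a)$ are both rigid form a dense open subset of $U$. Corollary \ref{c1} applies at each of them, with $R$ small. By Propositions \ref{p9} and \ref{p10} and Corollary \ref{c2}, $m=n$ and $\Phi(a)\in\{a,a^*\}$ for these classes. By continuity, the latter holds for all $a\in U$.

It remains to see that $\Phi$ cannot switch between the two possibilities. Let $B$ be a ball of $\N_n$ with $[B]\subset U$. Let $B_1$ be the set of norms in $B$ which have the form
$$
x\mapsto p(x)+\lambda(|x|+|x_1|),\qquad p\in\N_n,\ \lambda>0 .
$$
The set $B_1$ is convex and dense in $B$. Each $q\in B_1$ is strictly convex and not differentiable, so $q^*$ is differentiable and $[q]\ne[q]^*$. The two closed conditions $\Phi[q]=[q]$ and $\Phi[q]=[q]^*$ thus partition the connected set $B_1$. One of them holds on all of $B_1$, and by density on all of $B$.

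We have shown that $U$ is covered by the interiors of the sets $\{a:\Phi(a)=a\}$ and $\{a:\Phi(a)=a^*\}$. These interiors are disjoint, since every ball contains a class with $a\ne a^*$. As $U$ is connected, one of them equals $U$.
\end{proof}

For operators defined on the whole compactum, the hypotheses can be weakened further.

\begin{Cor}\label{c3}
Let $n\ge2$. For a map $\Phi:\M_n\to\M_n$ the following are equivalent:
\begin{itemize}
\item[i)] $\Phi$ preserves the Banach--Mazur distance,
\item[ii)] $\Phi$ does not decrease the Banach--Mazur distance,
\item[iii)] $\Phi$ is onto and does not increase the Banach--Mazur distance,
\item[iv)] $\Phi$ is the identity or the duality map.
\end{itemize}
In particular, the isometry group of $\M_n$ has exactly two elements.
\end{Cor}

\begin{proof}
On a compact metric space, each of (i), (ii), (iii) is equivalent to $\Phi$ being a bijective isometry (see \cite[Section 1.6]{BBI}). The space $\M_n$ is connected, being the image of the convex set $\N_n$, so Theorem \ref{t1} applies. The two maps in (iv) are distinct, as seen in the proof of that theorem.
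\end{proof}

The local form of Theorem \ref{t1} says that a normed space can be recovered, up to duality, from the mutual distances between the spaces close to it.

\begin{Cor}\label{c4}
Let $X$ and $Y$ be real normed spaces of finite dimensions $n,m\ge2$. Then $Y$ is linearly isometric to $X$ or to $X^*$ if and only if some open ball around $X$ in $\M_n$ can be mapped isometrically onto an open ball around $Y$ in $\M_m$, with $X$ going to $Y$.
\end{Cor}

\begin{proof}
The ``only if'' statement is clear. Open balls of $\M_n$ are connected, being images of convex sets, so the converse follows from Theorem \ref{t1}.
\end{proof}

The characterization is also stable under small errors.

\begin{Cor}\label{c5}
For all $n\ge2$ and $\varepsilon>0$ there is $\delta>0$ with the following property. If $\Phi:\M_n\to\M_n$ satisfies $|\rho(\Phi a,\Phi b)-\rho(a,b)|\le\delta$ for all $a,b$, then either $\rho(\Phi a,a)\le\varepsilon$ for all $a$, or $\rho(\Phi a,a^*)\le\varepsilon$ for all $a$.
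\end{Cor}

\begin{proof}
Otherwise, take counterexamples $\Phi_j$ with $\delta_j\to0$. A subsequence converges at every point of a countable dense subset of $\M_n$, and its limit extends to a distance preserving map. Since $\M_n$ is totally bounded and $\delta_j\to0$, this subsequence converges uniformly on $\M_n$. This contradicts Corollary \ref{c3}.
\end{proof}

Our proof uses the finite dimension in an essential way, through the existence of optimal positions and the volume argument of Lemma \ref{l1}. We do not know whether Corollary \ref{c3} has an analogue, for surjective isometries, on the class of all spaces isomorphic to $\ell_2$. That would be the counterpart of the passage from \cite{AM} to \cite{IRS}. We also do not know the isometries of the Banach--Mazur compactum of convex bodies which are not assumed to be symmetric.

\begin{thebibliography}{99}

\bibitem{AM} S. Artstein-Avidan, V. Milman, The concept of duality in convex analysis, and the characterization of the Legendre transform. {\it Ann. of Math.} {\bf 169} (2009) 661--674.

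\bibitem{AuG} P.-C. Aubin-Frankowski, S. Gaubert, Order isomorphisms of sup-stable function spaces: continuous, Lipschitz, $c$-convex, and beyond. arXiv:2404.06857.

\bibitem{BoD} F. F. Bonsall, J. Duncan, {\it Numerical Ranges of Operators on Normed Spaces and of Elements of Normed Algebras}. Cambridge University Press, 1971.

\bibitem{BoS} K. J. B\"or\"oczky, R. Schneider, A characterization of the duality mapping for convex bodies. {\it Geom. Funct. Anal.} {\bf 18} (2008) 657--667.

\bibitem{BBI} D. Burago, Yu. Burago, S. Ivanov, {\it A Course in Metric Geometry}. American Mathematical Society, 2001.

\bibitem{ChL} L. Cheng, S. Luo, On order preserving and order reversing mappings defined on cones of convex functions. {\it Sci. China Math.} {\bf 64} (2021); arXiv:1708.06548.

\bibitem{FrM} S. Francaviglia, A. Martino, The isometry group of Outer Space. {\it Adv. Math.} {\bf 231} (2012) 1940--1973.

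\bibitem{Gru} P. M. Gruber, The endomorphisms of the lattice of norms in finite dimensions. {\it Abh. Math. Sem. Univ. Hamburg} {\bf 62} (1992) 179--189.

\bibitem{GrL} P. M. Gruber, G. Lettl, Isometries of the space of convex bodies in Euclidean space. {\it Bull. London Math. Soc.} {\bf 12} (1980) 455--462.

\bibitem{Hae} T. Haettel, Injective metrics on buildings and symmetric spaces. {\it Bull. London Math. Soc.} {\bf 54} (2022) 2297--2313.

\bibitem{IRS} A. N. Iusem, D. Reem, B. F. Svaiter, Order preserving and order reversing operators on the class of convex functions in Banach spaces. {\it J. Funct. Anal.} {\bf 268} (2015) 73--92.

\bibitem{IvT} A. O. Ivanov, A. A. Tuzhilin, Isometry group of Gromov--Hausdorff space. {\it Mat. Vesnik} {\bf 71} (2019) 123--154.

\bibitem{Jac} N. Jacobson, {\it Lie Algebras}. Interscience, 1962.

\bibitem{Nus} R. D. Nussbaum, Hilbert's projective metric and iterated nonlinear maps. {\it Mem. Amer. Math. Soc.} {\bf 75} (1988), no. 391.

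\bibitem{Roc} R. T. Rockafellar, {\it Convex Analysis}. Princeton University Press, 1970.

\bibitem{RoT} M. Roelands, S. Tiersma, An order-theoretic characterization of JB-algebras. arXiv:2507.09526.

\bibitem{Roy} H. L. Royden, Automorphisms and isometries of Teichm\"uller space. In {\it Advances in the Theory of Riemann Surfaces}, Ann. of Math. Studies {\bf 66}, Princeton University Press, 1971, 369--383.

\bibitem{Tom} N. Tomczak-Jaegermann, {\it Banach--Mazur Distances and Finite-Dimensional Operator Ideals}. Longman, 1989.

\bibitem{Wal} C. Walsh, Gauge-reversing maps on cones, and Hilbert and Thompson isometries. {\it Geom. Topol.} {\bf 22} (2018) 55--104.

\end{thebibliography}

\end{document}
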